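\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Local spectral gap in simple Lie groups via entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Boutonnet, Ioana and Salehi Golsefidy
that a dense subgroup with algebraic entries of a connected simple Lie group
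acts by translations with local spectral gap. The proof uses no sum-product or
product theorem, no Balog--Szemer\'edi--Gowers lemma and no escape from
subgroups. Its core is an entropy argument showing that almost invariant
densities have full dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
A dense subgroup $\Gamma$ of a compact group $G$ has spectral gap if there is no
sequence of almost $\Gamma$-invariant unit vectors of mean zero in $L^2(G)$.
Bourgain and Gamburd proved this for subgroups with algebraic entries of $SU(2)$
and of $SU(d)$ \cite{BG08,BG12}, and Benoist and de Saxc\'e treated all compact
simple Lie groups \cite{BdS16}. After work of Bourgain and Yehudayoff on
$SL_2(\mathbb R)$ \cite{BY13}, Boutonnet, Ioana and Salehi Golsefidy
\cite{BISG17} extended the theorem to all simple Lie groups, using the following
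notion.

\begin{definition}
Let $B\subset G$ have finite Haar measure. The translation action
$\Gamma\curvearrowright G$ has \emph{local spectral gap} with respect to $B$ if,
for some finite $S\subset\Gamma$ and some $\kappa>0$, every $\xi\in L^2(G)$ with
$\int_B\xi=0$ satisfies
$$\|\xi\|_{L^2(B)}\leqslant\kappa\sum_{\gamma\in S}
\|\xi(\gamma^{-1}\,\cdot)-\xi\|_{L^2(B)}.$$
\end{definition}

These proofs share one design. First the random walk is shown to avoid
neighborhoods of proper subgroups. In \cite{BISG17} this takes ping-pong over
several local fields and an effective Nullstellensatz. Next the walk is
flattened by the Balog--Szemer\'edi--Gowers lemma \cite{Ta08} and a product
theorem \cite{dS15}, which rests on the discretized sum-product theorem
\cite{Bo03}. A mixing inequality ends the argument. Later work
\cite{HdS18,MY26} follows the same route. We know of no earlier proof, even for
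$SU(2)$, that avoids discretized sum-product and product theorems. This paper
gives one.

\subsection{Statement of the results}
We prove \cite[Theorem A]{BISG17} in full.

\begin{main}[local spectral gap]\label{A}
Let $\Gamma$ be a dense subgroup of a connected simple Lie group $G$. Suppose
that, in some basis of the Lie algebra $\fg$, all the matrices $\Ad(\gamma)$,
$\gamma\in\Gamma$, have algebraic entries. Then $\Gamma\curvearrowright G$ has
local spectral gap with respect to every measurable set $B\subset G$ with compact
closure and non-empty interior.
\end{main}

Call a sequence of functions $F_n\geqslant0$ on $G$ \emph{almost invariant} if,
for all compact $K\subset G$ and all $\gamma\in\Gamma$,
\begin{equation}\label{ai}
\sup_n\int_KF_n<\infty\qquad\text{and}\qquad
\int_K|F_n(\gamma x)-F_n(x)|\,dx\to0 .
\end{equation}
Let $N(A,\delta)$ be the least number of balls of radius $\delta$ covering $A$.
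The main step is the following.

\begin{main}[full dimension]\label{B}
Let $\Gamma<G$ be as in Theorem \ref{A}, let $(F_n)$ be almost invariant, and let
$\theta<\dim G$. If $\delta_n\to0$ and the measurable sets $A_n$ lie in a fixed
compact set and satisfy $N(A_n,\delta_n)\leqslant\delta_n^{-\theta}$, then
$\int_{A_n}F_n\to0$.
\end{main}

In \cite{BISG17}, Theorem \ref{A} is derived from a restricted spectral gap
theorem, their Theorem B. We do not need that result, but we recover it as a
consequence.

\begin{mcor}[restricted spectral gap]\label{C}
Let $\Gamma<G$ be as in Theorem \ref{A}. For every neighborhood $U$ of $1$ and
every measurable $B\subset G$ with compact closure, there is a finite set
$T\subset\Gamma\cap U$ such that
$\mu=\frac1{2|T|}\sum_{g\in T}(\delta_g+\delta_{g^{-1}})$ satisfies
$\|\mu*f\|_2<\frac12\|f\|_2$ for all $f\neq0$ in a closed subspace of $L^2(B)$ of
finite codimension.
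\end{mcor}

\begin{remark}
Besides textbook facts, we use two results: the existence of dense free
subgroups \cite{BrG03} and Kesten's bound \cite{Ke59}. Both are stated in
Section \ref{escape}. We argue by contradiction, and do not recover the
quantitative form of restricted spectral gap given in \cite{BISG17}.
\end{remark}

\begin{remark}
Algebraicity enters only through Lemma \ref{free}, an exponential separation of
words in two free generators. So the three results hold for any countable dense
subgroup satisfying that lemma. This may be useful in the setting of
\cite{MY26}, where separation is known and escape from subgroups is the obstacle.
\end{remark}

\subsection{On the proof of local spectral gap}
The usual flattening argument has to classify approximate subgroups. We only
have to understand densities that are almost invariant under $\Gamma$, and this
is much easier.

{\bf Escaping small sets.} Kesten's bound and the separation of words show that
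an almost invariant density has positive dimension. So does its image under
$x\mapsto\Ad(x)v$, for any $v\neq0$.

{\bf Full dimension.} Take independent samples $X,X'$ from an almost invariant
density of least dimension, and put $Z=X^{-1}X'$. The law of $X$ given $Z$ is
again almost invariant. By minimality, $Z$ carries almost no information about
$X$ at most scales. If $X$ has some entropy at such a scale, the density has an
approximate period of that size. The periods form an $\Ad(\Gamma)$-invariant
closed subgroup of $\fg$, so they fill $\fg$ and the entropy is full. It remains
to exclude long gaps, that is, runs of scales with almost no entropy. At the
start of a gap we find a small displacement of low entropy whose law is almost
invariant under conjugation. This contradicts the first step.

{\bf Flattening and mixing.} Theorem \ref{B} says that small sets expand. Nash's
argument \cite{Na58} turns this into flattening of a random walk, and the
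multiplicity argument of Sarnak and Xue \cite{SX91} turns flattening into a
spectral gap.

Several ideas are borrowed. The alternative between empty and full scales comes
from Hochman's inverse theorem \cite{Ho14}. Conditionally independent copies are
used as in \cite{Ta10}, and conditioning an entropy minimizer as in
\cite{GGMT25}. Right translates of almost invariant sets are combined in
\cite{AE12}, and free pairs near the identity are used in \cite{CG85}. The use of
Kesten's bound with separation of words, the dyadic decomposition, and the plan
of flattening followed by mixing all come from \cite{GJS99,BG08,BG12,BISG17}.

\subsection{Organization of the paper}
Section \ref{prelim} collects operations on almost invariant sequences. Sections
\ref{escape} and \ref{full} prove Theorem \ref{B}. Sections \ref{flat} and
\ref{mix} treat flattening and mixing, and Section \ref{end} proves Theorem
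\ref{A} and Corollary \ref{C}.

\section{Preliminaries}\label{prelim}

\subsection{Terminology}
Throughout, $\Gamma<G$ are as in Theorem \ref{A} and $d=\dim G\geqslant3$. The
group $G$ is unimodular. Its center is discrete and may be infinite. Since the
center and $\Ad(\Gamma)$ are countable, so is $\Gamma$.

Fix a left-invariant Riemannian distance. Put $|x|=\dist(x,1)$ and
$B_r=\{|x|\leqslant r\}$. Right translations by elements of a compact set are
uniformly bi-Lipschitz. We write $F(A)=\int_AF$,
$\lambda_gf(x)=f(g^{-1}x)$ and $R_gf(x)=f(xg)$. Constants in $O(\cdot)$ depend
neither on $n$ nor on the scales. We pass to subsequences freely.

For $0<\delta\leqslant1$ let $q_\delta(g)=c_\delta\max(\delta-|g|,0)$, normalized
to have integral $1$, and put $Q_\delta=\int q_\delta(g)R_g\,dg$. This operator
commutes with left translations. The function $q_\delta$ is $O(\delta^{-d})$ and
has Lipschitz constant $O(\delta^{-d-1})$. Hence, for $u\in B_1$ and $K$ compact,
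\begin{gather}
\int_K|Q_\delta F(uy)-Q_\delta F(y)|\,dy\leqslant
C_K\frac{|u|}{\delta}\int_{B_1KB_1}|F|,\label{lip1}\\
\|(R_u-1)Q_\delta\|_{L^2\to L^2}=O(|u|/\delta).\label{lip2}
\end{gather}

\subsection{Basic properties of almost invariant sequences}

\begin{lemma}\label{restrict}
Let $(F_n)$ be almost invariant.
\begin{enumerate}
\item A subsequence of $F_n\,dx$ converges vaguely to a multiple of Haar measure.
\item Let $E_n\subset G$ be measurable and $L_n\to\infty$. There are finite sets
$T_n\subset\Gamma$ containing $1$ such that $(\one_{T_nE_n}F_n)$ is almost
invariant and, for large $n$, both $|T_n|$ and
$\max_{\gamma\in T_n}\|\Ad\gamma\|$ are at most $L_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A vague limit is $\Gamma$-invariant, hence $G$-invariant.

(2) Exhaust $\Gamma$ by finite symmetric sets $S_j\ni1$, and $G$ by compact balls
$K_j$. The sets $S_j^iE_n$ increase with $i$. So one of them, say $E'$, with
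$i\leqslant j\sup_nF_n(S_jK_j)$, satisfies
$F_n((S_jE'\setminus E')\cap S_jK_j)\leqslant1/j$. If $\gamma\in S_j$ and exactly
one of $x,\gamma x$ lies in $E'$, then the other lies in $S_jE'\setminus E'$.
Therefore
$$\int_{K_j}|(\one_{E'}F_n)(\gamma x)-(\one_{E'}F_n)(x)|\,dx\leqslant
\int_{K_j}|F_n(\gamma x)-F_n(x)|\,dx+\frac2j .$$
Let $j=j(n)$ tend to infinity slowly, and take $T_n=S_j^i$.
\end{proof}

We also consider functions $F_n\geqslant0$ on $G\times\Omega_n$, where $\Omega_n$
is a $\sigma$-finite measure space of \emph{marks} on which $\Gamma$ acts
trivially. Such a sequence is almost invariant if \eqref{ai} holds with
$K\times\Omega_n$ in place of $K$. Marks can be frozen:

\begin{lemma}\label{select}
Let $(F_n)$ be almost invariant on $G\times\Omega_n$. Let $K$ be compact, and let
$E_n\subset K\times\Omega_n$ satisfy $F_n(E_n)\geqslant p>0$. Then there are
$\omega_n\in\Omega_n$ and $c_n>0$ such that $c_nF_n(\cdot,\omega_n)$ is almost
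invariant and gives mass $1$ to $\{x:(x,\omega_n)\in E_n\}$.
\end{lemma}

\begin{proof}
With $S_j,K_j$ as above, put
$$\Psi_n(\omega)=\sum_j\epsilon_j\int_{K_j}F_n(x,\omega)\,dx+
j_n\sum_{\gamma\in S_{j_n}}\int_{K_{j_n}}|F_n(\gamma x,\omega)-F_n(x,\omega)|\,dx.$$
For suitable $\epsilon_j>0$, and $j_n\to\infty$ slowly, we have
$\int\Psi_n\leqslant2$ for large $n$. Let $e_n(\omega)$ be the mass that
$F_n(\cdot,\omega)$ gives to the slice of $E_n$. As $\int e_n\geqslant p$, some
$\omega_n$ has $0<e_n(\omega_n)<\infty$ and
$\Psi_n(\omega_n)\leqslant2e_n(\omega_n)/p$. Take $c_n=1/e_n(\omega_n)$.
\end{proof}

\begin{lemma}\label{build}
Almost invariance is preserved by the following operations.
\begin{enumerate}
\item Passing from $F_n(x)$ to $F_n(x)F_n(xz)$, with mark $z$ in a fixed compact
set.
\item Passing from $F_n(x,\omega)$ to
$F_n(x,\omega)F_n(x\zeta,\omega)/F_n(xB_{\rho_n},\omega)$, with marks $\omega$
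and $\zeta\in B_{\rho_n}$. Here $0<\rho_n\leqslant1$, the denominator is the mass
of $xB_{\rho_n}$ under $F_n(\cdot,\omega)$, and the quotient is $0$ where the
denominator vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Fubini's theorem and the triangle inequality.

For (2), fix $n$ and $\omega$, and let
$\kappa^F_x(\zeta)=F(x\zeta)/F(xB_\rho)$. This has integral at most $1$ over
$B_\rho$, which gives local boundedness. If $F(xB_\rho)>0$, then for any
$F'\geqslant0$,
$$\|\kappa^F_x-\kappa^{F'}_x\|_1\leqslant2\,|F-F'|(xB_\rho)/F(xB_\rho).$$
Covering $yB_\rho$ by $O(1)$ sets of diameter at most $\rho$ shows that
$\int_{yB_\rho}F(x)/F(xB_\rho)\,dx=O(1)$. By Fubini,
$$\int_K\|F(x)\kappa^F_x-F'(x)\kappa^{F'}_x\|_1\,dx=
O\Big(\int_{KB_1}|F-F'|\Big).$$
Take $F'=F(\gamma\,\cdot)$, for which $\kappa^{F'}_x=\kappa^F_{\gamma x}$, and
integrate over $\omega$.
\end{proof}

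\section{Escape from small sets}\label{escape}

This section contains all the arithmetic in the proof.

\begin{proposition}\label{dioph}
There is $\beta_0>0$ with the following property. Let $(F_n)$ be almost
invariant, let $v_n\to v\neq0$ in $\fg$, and let $\delta_n\to0$. If
$A_n\subset\fg$ are Borel sets with
$N(A_n,\delta_n)\leqslant\delta_n^{-\beta_0}$, then for every compact $K$,
$$F_n(\{x\in K:\Ad(x)v_n\in A_n\})\to0.$$
\end{proposition}

\begin{lemma}\label{free}
Every neighborhood of $1$ contains elements $s_1,s_2\in\Gamma$ that freely
generate a free group and satisfy the following, for some $C_1>1$. If
$k\geqslant1$ and $\gamma\neq\gamma'$ are words of length at most $2k$ in
$s_1^{\pm1},s_2^{\pm1}$, then $\|\Ad\gamma-\Ad\gamma'\|\geqslant C_1^{-k}$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{BrG03}, a dense subgroup of a connected semisimple real Lie
group contains two elements generating a dense free subgroup. In such a subgroup
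of $\Gamma$, choose non-commuting elements $s_1,s_2$ in the given neighborhood.
They generate freely. The group they generate has trivial center, so $\Ad$ is
injective on it.

The entries of $\Ad s_i^{\pm1}$ lie in a number field, and become algebraic
integers after multiplication by some $q\in\mathbb N$. A non-zero entry of
$q^{2k}(\Ad\gamma-\Ad\gamma')$ is then an algebraic integer whose conjugates are
all at most $e^{O(k)}$ in modulus. Their product has modulus at least $1$, so the
entry has modulus at least $e^{-O(k)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dioph}]
Let $G$ act diagonally on $G^d$, and fix $\psi_0\geqslant0$ in $C_c(G^d)$ with
$\|\psi_0\|_2=1$. Take $s_1,s_2$ from Lemma \ref{free}, so close to $1$ that
$\langle\lambda_s\psi_0,\psi_0\rangle>0.9$ for
$s\in\{s_1^{\pm1},s_2^{\pm1}\}$. Let $\mu$ be uniform on these four elements.
Kesten's theorem \cite{Ke59} states that $\mu$ has norm $\sqrt3/2$ on $\ell^2$ of
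the free group. Hence $\mu^{*2k}(\gamma)\leqslant0.75^k$ for all $\gamma$. Put
$\beta_0=\ln(1.08)/(8d\ln C_1)$.

Suppose the conclusion fails. Apply Lemma \ref{restrict}(2) to
$E_n=\{x:\Ad(x)v_n\in A_n\}$, then Lemma \ref{restrict}(1), and rescale. We may
thus assume that $F_n\,dx$ tends to Haar measure, and that $F_n(x)=0$ unless
$\Ad(x)v_n\in A_n'$. Here $A_n'=\Ad(T_n)A_n$ satisfies
$N(A_n',\delta_n)\leqslant\delta_n^{-2\beta_0}$.

For $x=(x_1,\dots,x_d)\in G^d$, let $\Theta_n(x)$ be the matrix with columns
$\Ad(x_i)v_n$. Define $\Theta$ likewise with $v$. Since $\Ad(G)v$ spans $\fg$,
the analytic function $\det\Theta$ is non-zero almost everywhere. So we can
replace $\psi_0$ by a nearby unit vector $\psi\geqslant0$ in $C_c(G^d)$,
supported in $\{\det\Theta\neq0\}$, and still have
$\langle\lambda_s\psi,\psi\rangle>0.9$. For large $n$, the matrices
$\Theta_n^{\pm1}$ are uniformly bounded on $\supp\psi$.

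Put $\varphi_n(x)=\psi(x)\prod_i\sqrt{F_n(x_i)}$. Almost invariance and vague
convergence give $\|\varphi_n\|_2\to1$ and
$\langle\lambda_s\varphi_n,\varphi_n\rangle\to\langle\lambda_s\psi,\psi\rangle$.
By Jensen's inequality for the spectral measure of $\lambda(\mu)$, for large $n$
and all $k$,
\begin{equation}\label{lower}
\sum_\gamma\mu^{*2k}(\gamma)\langle\lambda_\gamma\varphi_n,\varphi_n\rangle
\geqslant0.81^k\|\varphi_n\|_2^2 .
\end{equation}

Split $\{\varphi_n\neq0\}$ into at most $\delta_n^{-2d\beta_0}$ pieces, on each
of which $\Theta_n$ varies by $O(\delta_n)$. Let $\varphi_{n,i}$ be the
restrictions of $\varphi_n$ to the pieces. If $\gamma$ moves a point $x$ of piece
$i$ into piece $j$, then $\Ad\gamma=\Theta_n(\gamma x)\Theta_n(x)^{-1}$ is
determined by $(i,j)$ up to $O(\delta_n)$. Take
$k=\lfloor\ln(1/\delta_n)/(2\ln C_1)\rfloor$, so that
$C_1^{-k}\geqslant\delta_n^{1/2}$. By Lemma \ref{free}, for large $n$ each pair
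$(i,j)$ arises from at most one $\gamma\in\supp\mu^{*2k}$. So the left side of
\eqref{lower} is at most
$$0.75^k\Big(\sum_i\|\varphi_{n,i}\|_2\Big)^2\leqslant
0.75^k\,\delta_n^{-2d\beta_0}\|\varphi_n\|_2^2 .$$
Thus $1.08^k\leqslant\delta_n^{-2d\beta_0}$, which is false for large $n$.
\end{proof}

\section{Full dimension}\label{full}

We now prove Theorem \ref{B}. Let $D$ be the infimum of the $\theta\geqslant0$
for which its conclusion fails for some $(F_n)$, $(A_n)$ and $(\delta_n)$.
Clearly $D\leqslant d$. We must show that $D=d$.

\subsection{An extremal sequence}
Given a counterexample with exponent $\theta>D$, apply Lemma \ref{restrict} with
$E_n=A_n$ and rescale. The resulting sequence tends to Haar measure, and its
$n$-th term vanishes outside a set with $\delta_n$-covering number at most
$\delta_n^{-\theta-o(1)}$. Let $\theta$ decrease to $D$ and diagonalize. We obtain
an almost invariant sequence $(F_n)$ and integers $t_n\to\infty$ such that
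\begin{itemize}
\item $F_n\,dx$ converges vaguely to Haar measure;
\item $F_n$ vanishes outside a set covered by $2^{(D+o(1))t_n}$ balls of radius
$2^{-t_n}$.
\end{itemize}
We fix this sequence and usually omit the index $n$.

Identify $\fg$ with $\mathbb R^d$, fix a small $r_0>0$, and put
$V=\exp([-r_0,r_0)^d)$. For $x$ near $1$ and an integer $s\geqslant0$, the
\emph{cell} $[x]_s$ is the image under $\exp$ of the half-open cube of the grid
$r_02^{-s}\mathbb Z^d$ that contains $\log x$. It has diameter $O(2^{-s})$, and a
ball of radius $O(2^{-s})$ meets $O(1)$ cells of level $s$. So knowing a point up
to $O(2^{-s})$ determines its cell up to $O(1)$ bits of entropy.

Let $X,X'$ be independent with density $f=\one_VF/F(V)$, and let $Z=X^{-1}X'$.
For $z\in V^{-1}V$ put
$$f_z(x)=f(x)f(xz),\qquad F_z(x)=F(x)F(xz).$$
The pair $(X,Z)$ has density $f_z(x)=O(F_z(x))$. By Lemma \ref{build}(1),
$F_z(x)$ is almost invariant with mark $z$. With Shannon entropy measured in
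bits, define
$$h(s)=H([X]_s),\qquad h_Z(s)=H([X]_s\mid Z),\qquad I(s)=h(s)-h_Z(s).$$
Thus $I(s)$ is the mutual information of $[X]_s$ and $Z$. It is non-negative and
non-decreasing. For $a\leqslant b$,
$$0\leqslant h_Z(b)-h_Z(a)\leqslant h(b)-h(a)\leqslant d(b-a).$$

\begin{lemma}\label{minimal}
We have $h(t)=(D+o(1))t$ and $I(t)=o(t)$.
\end{lemma}

\begin{proof}
The bound on the support gives $h(t)\leqslant(D+o(1))t$. Let $\theta<D$, and let
$E$ be the set of $(x,z)$ such that the cell $[x]_t$ has probability at least
$2^{-\theta t}$ given $Z=z$. Each slice of $E$ consists of at most $2^{\theta t}$
cells. By Lemma \ref{select} and the definition of $D$, the mass of $E$ under
$F_z(x)$ tends to $0$. So $\mathbb P((X,Z)\in E)\to0$, and
$h_Z(t)\geqslant(\theta-o(1))t$.
\end{proof}

We will use one inequality twice. Let $W$ be either $Z$ or a constant. Let
$\tilde X$ be a conditionally independent copy of $X$ given $([X]_a,W)$. By
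revealing whether $\tilde X$ is within $2^{-a-m}$ of $X$, we get
\begin{equation}\label{far}
\begin{split}
H([X]_{a+m}\mid[X]_a,W)&=H([\tilde X]_{a+m}\mid X,W)\\
&\leqslant C_2+dm\,\mathbb P\big(\dist(X,\tilde X)>2^{-a-m}\big),
\end{split}
\end{equation}
where $C_2$ does not depend on $m$.

\subsection{From some entropy to full entropy}

\begin{lemma}\label{saturate}
There is a constant $C_0$ such that the following holds for every fixed
$m\geqslant1$. Suppose that along a subsequence we have integers $a<b$ with
$$a\to\infty,\qquad b-a\to\infty,\qquad I(b)-I(a)\to0,\qquad
h(a+m)-h(a)\geqslant C_0 .$$
Then $h(a+2m)-h(a)\geqslant2dm-C_0$ along a further subsequence.
\end{lemma}

\begin{proof}
Put $r=2^{-a}$, $\bar F=Q_{2^{-2m}r}F$ and $\bar f=Q_{2^{-2m}r}f$. The sequence
$\bar F$ is almost invariant. Call $w\in\fg$ a \emph{period} on an open set
$O\subset G$ if
$$\int_K|\bar F(\exp(rw)y)-\bar F(y)|\,dy\to0\qquad
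\text{for all compact }K\subset O.$$

{\bf Step 1.} \emph{There is a non-zero period on the interior of $V$.}

Let $\tilde X$ be a conditionally independent copy of $X$ given $[X]_a$. If
$C_0\geqslant C_2+1$, then \eqref{far} shows that
$\dist(X,\tilde X)>2^{-m}r$ with probability at least $1/(dm)$.

For a cell $c$, let $\nu_c$ be the density of $Z$ given $X\in c$. It is an
average of the functions $f(x'\,\cdot)$ with $x'\in c$. The difference
$I(b)-I(a)$ is the expected Kullback--Leibler divergence of $\nu_{[X]_b}$ from
$\nu_{[X]_a}$. So Pinsker's inequality gives
$\mathbb E\|\nu_{[X]_b}-\nu_{[\tilde X]_b}\|_1\to0$. Hence there are
$x,\tilde x\in V$ with
$$2^{-m}r<\dist(x,\tilde x)=O(r),\qquad\|\nu_{[x]_b}-\nu_{[\tilde x]_b}\|_1\to0.$$
Apply $Q_{2^{-2m}r}$. Since $2^{-b}/r\to0$, estimate \eqref{lip1} gives
$\|\bar f(x\,\cdot)-\bar f(\tilde x\,\cdot)\|_1\to0$.

Write $\tilde xx^{-1}=\exp(rv_n)$, and pass to a subsequence with
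$v_n\to v\neq0$. By \eqref{lip1} again,
$\|\bar f(\exp(rv)\,\cdot)-\bar f\|_1\to0$. On a compact subset of the interior
of $V$ we have $\bar f=\bar F/F(V)$ for large $n$. So $v$ is a period there.

{\bf Step 2.} \emph{Every $w\in\fg$ is a period on $G$.}

The periods on a given open set form a closed subgroup of $\fg$. This follows
from \eqref{lip1} and $\exp(rw)\exp(rw')=\exp(r(w+w')+O(r^2))$. By almost
invariance, if $w$ is a period on $O$ and $\gamma\in\Gamma$, then $\Ad(\gamma)w$
is a period on $\gamma O$.

Take a connected open set $O\ni1$ with $O^{-1}O\subset V$. The group of periods
on $O$ contains $\Ad(\Gamma\cap O)v$, hence $\Ad(O)v$. Its identity component is
a linear subspace containing $\Ad(g)v-v$ for all $g\in O$, and so by analyticity
for all $g\in G$. These vectors span a non-zero $\Ad(G)$-invariant subspace,
which must be $\fg$. Thus every $w$ is a period on $O$, and therefore on each
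$\gamma O$. These sets cover $G$.

{\bf Step 3.} \emph{Conclusion.}

Integrate Step 2 over $w$ in a large fixed ball, using dominated convergence. We
obtain
$$\sum_c\frac1{|c|}\int_c\int_c|\bar F(y')-\bar F(y)|\,dy'\,dy\to0,$$
where $c$ runs over the cells of level $a$ in $V$ and $|c|$ is Haar measure. By
vague convergence, the mass of $F$ within $O(r)$ of $\partial V$ tends to $0$. So
$\bar f$ is within $o(1)$ in $L^1$ of a density that is constant on cells of
level $a$.

Now $\bar f$ is the density of $Y=X\omega$, where $\omega$ is independent of $X$
with density $q_{2^{-2m}r}$. The $2^{2dm}$ subcells of level $a+2m$ of a cell of
level $a$ have asymptotically equal measures. Hence
$H([Y]_{a+2m})-H([Y]_a)\to2dm$. Since $\dist(X,Y)\leqslant2^{-a-2m}$, replacing
$Y$ by $X$ changes each entropy by at most a constant independent of $m$. Choose
$C_0$ accordingly.
\end{proof}

\subsection{Absence of long gaps}
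Put $\beta=\beta_0/13$.

\begin{lemma}\label{gaps}
Fix $m\geqslant6C_2$. There is $C_3$ such that the following holds for all large
$n$. If $a=0$ or $h_Z(a+m)-h_Z(a)\geqslant dm/2$, then
$$h(b)-h(a)\geqslant\beta(b-a)-C_3\qquad\text{for all }b\geqslant a.$$
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are such $a$ and $b$ with
$L=b-a\to\infty$ and $h(b)-h(a)\leqslant\beta L$. Recall that, by Markov's
inequality, a discrete random variable of entropy $H$ lies with probability at
least $5/6$ in a set of at most $2^{6H}$ values.

If $a$ stays bounded, then with probability at least $5/6$ the point $X$ lies in
a union of $O(2^{6\beta b})$ cells of level $b$. This contradicts Proposition
\ref{dioph}, applied with any fixed $v\neq0$. So we may assume $a\to\infty$.

Let $\tilde X$ be a conditionally independent copy of $X$ given $([X]_a,Z)$, and
put $\tilde X'=\tilde XZ$. Then $\tilde X$ and $\tilde X'$ both have density $f$.
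They are within $O(2^{-a})$ of $X$ and $X'$ respectively. Consider the
displacement
$$\xi=\tilde XX^{-1}=\tilde X'(X')^{-1}.$$
The first expression gives
$$H([\xi]_b\mid X)\leqslant H([\tilde X]_b\mid[\tilde X]_a)+O(1)
\leqslant\beta L+O(1).$$
The second gives the same bound for $H([\xi]_b\mid X')$. Since $X$ and $X'$ are
independent, any discrete $U$ satisfies
$I(U;X)+I(U;X')\leqslant I(U;X,X')\leqslant H(U)$, that is,
$H(U)\leqslant H(U\mid X)+H(U\mid X')$. Therefore
\begin{equation}\label{common}
H([\xi]_b)\leqslant2\beta L+O(1).
\end{equation}

Put $\zeta=X^{-1}\tilde X$ and $v=2^a\log\zeta$, so that $\Ad(X)v=2^a\log\xi$. We
have $\zeta\in B_\rho$, where $\rho=O(2^{-a})$ bounds the diameters of cells of
level $a$. By \eqref{far}, with probability at least $1/3$ the vector $v$ lies in
a fixed compact set $\mathcal K\subset\fg\setminus\{0\}$. By \eqref{common}, with
probability at least $5/6$ the vector $\Ad(X)v$ lies in a set $A$ with
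$N(A,2^{-L})=O(2^{12\beta L})$. Hence $(X,Z,\zeta)$ lies with probability at
least $1/6$ in
$$E=\{(x,z,\zeta):x\in V,\ v\in\mathcal K,\ \Ad(x)v\in A\}.$$

It remains to compare the law of $(X,Z,\zeta)$ with an almost invariant sequence.
Its density is at most $f_z(x)f_z(x\zeta)/f_z([x]_a)$, which is $O(J\Phi)$ for
$$\Phi(x,z,\zeta)=\frac{F_z(x)F_z(x\zeta)}{F_z(xB_\rho)},\qquad
J(x,z)=\frac{F_z(xB_\rho)}{f_z([x]_a)}.$$
The sets $cB_\rho$, for $c\subset V$ a cell of level $a$, have bounded overlap.
So
$$\mathbb E\,J(X,Z)\leqslant\int_{V^{-1}V}\sum_cF_z(cB_\rho)\,dz=O(1).$$
Thus $J=O(1)$ outside an event of probability $1/12$, and $\Phi(E)$ is bounded
away from $0$.

By Lemma \ref{build}, $\Phi$ is almost invariant with marks $(z,\zeta)$. Freeze
the marks by Lemma \ref{select}. This gives vectors $v_n\in\mathcal K$ and an
almost invariant sequence that gives mass $1$ to $\{x\in V:\Ad(x)v_n\in A\}$.
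Since $12\beta<\beta_0$, this contradicts Proposition \ref{dioph}.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Fix $m\geqslant6C_2$ so large that $\beta m\geqslant2C_0$ and
$dm\geqslant4(C_0+1)$. Put $M=\lfloor t/m\rfloor$. For $0\leqslant j<M$, let
$\Delta_jh=h((j+1)m)-h(jm)$, and define $\Delta_jh_Z$ likewise. Call $j$
\begin{itemize}
\item \emph{thin} if $\Delta_jh<C_0$;
\item \emph{full} if $\Delta_jh_Z\geqslant dm-C_0-1$;
\item \emph{regular} if $j$ is thin, or if both $j$ and $j+1$ are full.
\end{itemize}
No index is both thin and full.

{\bf Claim.} \emph{All but $o(M)$ indices are regular.}

Suppose that at least $\epsilon M$ indices are irregular along a subsequence. By
Lemma \ref{minimal}, we can choose integers $\ell_n\to\infty$ with $\ell_n=o(t)$
and $\ell_nI(t)=o(t)$. The sum of $I(jm+\ell_n)-I(jm)$ over
$\epsilon M/4\leqslant j\leqslant(1-\epsilon/4)M$ is at most $\ell_nI(t)=o(M)$.
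So some irregular $j$ in this range has $I(jm+\ell_n)-I(jm)\to0$. As $j$ is not
thin, Lemma \ref{saturate} gives
$\Delta_jh+\Delta_{j+1}h\geqslant2dm-C_0$ for infinitely many $n$. Each term is
at most $dm$, so each is at least $dm-C_0$. The increments of $h_Z$ differ from
these by $o(1)$. Hence $j$ and $j+1$ are full, a contradiction. This proves the
claim.

Call a maximal interval of non-full indices a \emph{gap}. A gap either starts at
$0$ or follows a full index, and that index is irregular. So there are $o(M)$
gaps.

Consider a gap of length $\ell$ containing $e$ irregular indices. Its other
indices are thin. Apply Lemma \ref{gaps} from the start of the preceding full
block, or from $0$, to the end of the gap. We get
$$\beta m\ell-C_3\leqslant dm(1+e)+C_0\ell .$$
Since $\beta m\geqslant2C_0$, this gives $\ell=O(1+e)$. Summing over the gaps
shows that all but $o(M)$ indices are full. Therefore
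$$(D+o(1))t=h(t)\geqslant(M-o(M))(dm-C_0-1),$$
and $D\geqslant d-(C_0+1)/m$. As $m$ can be arbitrarily large, $D=d$.\qed

\section{$\ell^2$-flattening}\label{flat}

Let $\chi:G\to[0,1]$ be compactly supported and equal to $1$ on a non-empty open
set $O$. For a finite symmetric set $S\subset\Gamma$, define
\begin{align*}
\mathcal Mu(x)&=u(x)+\frac1{2|S|}\sum_{s\in S}\chi(sx)^2\big(u(sx)-u(x)\big),\\
Pf(x)&=f(x)+\frac1{2|S|}\sum_{s\in S}\chi(sx)\big(\chi(x)f(sx)-\chi(sx)f(x)\big).
\end{align*}
The operator $\mathcal M$ describes a random walk that proposes a step $s$ and
accepts it with probability $\chi(sx)^2/2$. It preserves the measure
$\chi^2dx$, and $P(\chi u)=\chi\mathcal Mu$. The operator $P$ is self-adjoint on
$L^2(G)$, and
\begin{equation}\label{energy}
\langle(1-P)f,f\rangle=\frac1{4|S|}\sum_{s\in S}
\int|\chi(x)f(sx)-\chi(sx)f(x)|^2\,dx .
\end{equation}
In particular $0\leqslant P\leqslant1$. We also write $\chi$ for the operator of
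multiplication by $\chi$.

\begin{proposition}[flattening]\label{flattening}
If $\chi$ is Lipschitz, there are $S$ and $C_4$ such that, for all small $\delta$
and $k=\lceil C_4\ln(1/\delta)\rceil$,
$$\|P^k\chi Q_\delta\|_{\HS}^2=O(\delta^{-1/4}).$$
\end{proposition}

We first restate Theorem \ref{B} as an expansion property of $P$.

\begin{lemma}\label{extend}
Suppose that $\|\chi u_n\|_2\leqslant1$ and that, for all $\gamma\in\Gamma$,
$$\int\chi(x)^2\chi(\gamma x)^2|u_n(\gamma x)-u_n(x)|^2\,dx\to0.$$
Then there are functions $v_n$, bounded in $L^2_{\rm loc}(G)$, such that
$\|\chi(u_n-v_n)\|_2\to0$ and $\lambda_\gamma v_n-v_n\to0$ in
$L^2_{\rm loc}(G)$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Choose a locally finite Borel partition $G=\bigsqcup_jG_j$ and elements
$\gamma_j\in\Gamma$ with $\gamma_jG_j\subset O$. Put $v_n(x)=u_n(\gamma_jx)$ for
$x\in G_j$. As $\chi(\gamma_jx)=1$ on $G_j$, the hypothesis for the $\gamma_j$
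gives $\|\chi(u_n-v_n)\|_2\to0$. If $x\in G_j$ and $\gamma x\in G_i$, then
$v_n(\gamma x)-v_n(x)$ is the difference of the values of $u_n$ at two points of
$O$ related by $\gamma_i\gamma\gamma_j^{-1}$. Only finitely many pairs $(i,j)$
occur when $x$ lies in a compact set.
\end{proof}

\begin{lemma}\label{FK}
For every $\theta<d$ there are $S$ and $\eta,\rho_0>0$ with the following
property. If $\rho<\rho_0$, if $A\subset\supp\chi$ has
$N(A,\rho)\leqslant\rho^{-\theta}$, and if
$\|\one_A\chi u\|_2^2\geqslant\frac12\|\chi u\|_2^2$, then
$\|P(\chi u)\|_2^2\leqslant(1-\eta)\|\chi u\|_2^2$.
\end{lemma}

\begin{proof}
Otherwise, let $S_n$ exhaust $\Gamma$. Take counterexamples $u_n,A_n,\rho_n$ for
$S=S_n$, $\eta=1/(n|S_n|)$ and $\rho_0=1/n$, with $\|\chi u_n\|_2=1$. Since
$P^2\leqslant P$, formula \eqref{energy} shows that Lemma \ref{extend} applies.
The sequence $F_n=|v_n|^2$ is almost invariant, and
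$F_n(A_n)\geqslant\frac12-o(1)$. This contradicts Theorem \ref{B}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flattening}]
Take $S$ and $\eta$ from Lemma \ref{FK} with $\theta=d-\frac1{8(d+2)}$, and put
$C_4=2d/\eta$. For $y\in G$ let $u_0(x)=q_\delta(x^{-1}y)$ and
$u_j=\mathcal M^ju_0$. The kernel of $P^k\chi Q_\delta$ at $(x,y)$ is
$\chi(x)u_k(x)$, and it vanishes for $y$ outside a fixed compact set. So it is
enough to show that $\|\chi u_k\|_2^2\leqslant\delta^{-1/4}$.

For $u\geqslant0$, the definition of $\mathcal M$ gives
$\int\mathcal Mu\leqslant\int u+\int\chi^2u$. Left translations are isometries,
so $\operatorname{Lip}(\mathcal Mu)\leqslant\operatorname{Lip}(u)+O(\|u\|_\infty)$.
Also $\mathcal M$ is positive and contracts $L^\infty$. Hence, for
$j\leqslant k$,
$$u_j\geqslant0,\qquad\int\chi^2u_j\leqslant1,\qquad\int u_j\leqslant k+1,\qquad
\operatorname{Lip}(u_j)=O(\delta^{-d-1}).$$

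Suppose that $\|\chi u_j\|_2^2>\delta^{-1/4}$, and let
$A=\{x\in\supp\chi:u_j(x)\geqslant\frac12\delta^{-1/4}\}$. Then
$\int_{G\setminus A}\chi^2u_j^2\leqslant\frac12\delta^{-1/4}$, so $A$ carries at
least half of $\|\chi u_j\|_2^2$. Put $\rho=\delta^{d+2}$. On $AB_\rho$ we have
$u_j\geqslant\frac14\delta^{-1/4}$, so this set has measure at most
$4(k+1)\delta^{1/4}$. For small $\delta$ it follows that
$N(A,\rho)\leqslant\rho^{-d}\delta^{1/8}=\rho^{-\theta}$. By Lemma \ref{FK},
$\|\chi u_{j+1}\|_2^2\leqslant(1-\eta)\|\chi u_j\|_2^2$.

The norms $\|\chi u_j\|_2$ do not increase, $\|\chi u_0\|_2^2=O(\delta^{-d})$, and
$(1-\eta)^k\leqslant\delta^{2d}$. So
$\|\chi u_k\|_2^2\leqslant\delta^{-1/4}$.
\end{proof}

\section{A mixing inequality}\label{mix}

The next inequality replaces \cite[Theorem 5.1]{BISG17}. For compact $G$ it is
the usual high multiplicity estimate, as in \cite{BdS16}. For non-compact $G$ it
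is a local form of the orthogonality relations of the $ax+b$ group \cite{DM76}.

\begin{proposition}[mixing]\label{mixing}
For every unitary representation $\pi$ of $G$, all vectors $f,v$ and all
$u\in B_1$,
$$\int_{B_1}|\langle\pi(g)(\pi(u)-1)f,v\rangle|^2\,dg=
O(|u|)\,\|f\|^2\|v\|^2 .$$
\end{proposition}

\begin{proof}
We may assume that $\|f\|=\|v\|=1$ and that $|u|$ is small.

{\bf Case 1.} \emph{$G$ is compact.} Decompose $f$ and $v$ into isotypic
components, indexed by highest weights $\alpha$. By Schur orthogonality, the
integral is at most a constant times
$$\sum_{\alpha\neq0}\frac{\|\pi_\alpha(u)-1\|^2}{\dim\pi_\alpha}
\|f_\alpha\|^2\|v_\alpha\|^2 .$$
We have $\|\pi_\alpha(u)-1\|^2\leqslant2\|\pi_\alpha(u)-1\|=O(|u||\alpha|)$, and
$|\alpha|=O(\dim\pi_\alpha)$ by Weyl's dimension formula. The bound follows.

{\bf Case 2.} \emph{$G$ is not compact.} Consider the $E\in\fg$ such that
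$[H,E]=E$ for some $H\in\fg$. They include the restricted root vectors and form
an $\Ad(G)$-invariant set. So they contain a basis $E_1,\dots,E_d$ of $\fg$.
Write $u=u_1\cdots u_d$, with $u_i=\exp(\tau_iE_i)$ and $\tau_i=O(|u|)$. Since
$$\pi(u)-1=\sum_i(\pi(u_i)-1)\pi(u_{i+1}\cdots u_d),$$
we may assume that $u=n_\tau$, where $n_s=\exp(sE)$ and $E$ is one of the $E_i$.

Put $a_t=\exp(tH)$ and $f'=(\pi(n_\tau)-1)f$. Substitute $gn_sa_t$ for $g$,
average over $s,t\in[0,1]$, and absorb $\pi(g)$ into $v$. It then suffices to
show, for every unit vector $v$, that
\begin{equation}\label{axb}
\int_0^1\!\!\int_0^1|\langle\pi(n_s)\pi(a_t)f',v\rangle|^2\,ds\,dt=O(|\tau|).
\end{equation}

Write $\pi(n_s)=\int e^{is\xi}\,d\Pi(\xi)$, and let $J$ run over the intervals
$[j,j+1)$, $j\in\mathbb Z$. Any complex measure $\sigma$ on $\mathbb R$ satisfies
$\int_0^1|\hat\sigma|^2=O(\sum_J|\sigma|(J)^2)$, as one sees by bounding
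$\one_{[0,1]}$ by a Gaussian. So the integral over $s$ in \eqref{axb} is at most a
constant times
$$\sum_J\|\Pi(J)\pi(a_t)f'\|^2\,\|\Pi(J)v\|^2 .$$
From $a_t^{-1}n_sa_t=n_{e^{-t}s}$ we get
$\|\Pi(J)\pi(a_t)f'\|=\|\Pi(e^tJ)f'\|$. For $\xi\neq0$, the set of $t\in[0,1]$
with $\xi\in e^tJ$ has measure at most $e/|\xi|$. Hence, for every $J$,
$$\int_0^1\|\Pi(e^tJ)f'\|^2\,dt\leqslant\int_{\xi\neq0}\frac e{|\xi|}\,
|e^{i\tau\xi}-1|^2\,d\langle\Pi(\xi)f,f\rangle\leqslant2e|\tau| .$$
As $\sum_J\|\Pi(J)v\|^2=1$, this proves \eqref{axb}.
\end{proof}

\section{Proofs of Theorem \ref{A} and Corollary \ref{C}}\label{end}

\subsection{Proof of Theorem \ref{A}}
Choose a compactly supported Lipschitz function $\chi:G\to[0,1]$ equal to $1$ on
$B$. Take $S$, $P$ and $C_4$ from Proposition \ref{flattening}. Put
$\Delta_\delta=Q_{\delta/2}-Q_\delta$.

{\bf Step 1.} \emph{For small $\delta$ and
$k=\lceil2C_4\ln(1/\delta)\rceil$, we have
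$\|P^k\chi\Delta_\delta\|\leqslant\delta^{1/(5d)}$.}

Let $\|f\|_2=1$ and $\varphi=\Delta_\delta f$. Since
$\varphi=\int(q_{\delta/2}-q_\delta)(u)(R_u-1)f\,du$, Proposition \ref{mixing}
and Minkowski's inequality give
$$\int_{B_1}|\langle R_g\varphi,v\rangle|^2\,dg=O(\delta)\|v\|_2^2
\qquad\text{for all }v\in L^2(G).$$
Let $W=P^k\chi Q_{\delta^2}$. Sum this over $v=W^*e_i$, where $(e_i)$ is an
orthonormal basis. By Proposition \ref{flattening} at scale $\delta^2$,
$$\int_{B_1}\|WR_g\varphi\|_2^2\,dg=O(\delta)\|W\|_{\HS}^2=O(\delta^{1/2}).$$
Put $\rho=\delta^{1/(4d)}$. The ball $B_\rho$ has measure comparable to
$\delta^{1/4}$, so some $g\in B_\rho$ has $\|WR_g\varphi\|_2=O(\delta^{1/8})$. By
\eqref{lip2}, $\|(Q_{\delta^2}-1)R_g\varphi\|_2=O(\delta)$. Hence
$\|P^k\chi R_g\varphi\|_2=O(\delta^{1/8})$.

The operator $R_g$ commutes with left translations, and its commutator with
multiplication by a Lipschitz function has norm $O(\rho)$. As
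$\|P\|\leqslant1$, we get $\|[R_g,P^k\chi]\|=O(k\rho)$. Therefore
$$\|P^k\chi\varphi\|_2=\|R_gP^k\chi\varphi\|_2=O(\delta^{1/8}+k\rho),$$
which proves Step 1.

{\bf Step 2.} \emph{For small $\tau>0$, the operator $\Pi\chi$ is compact, where
$\Pi=\one_{[1-\tau,1]}(P)$.}

Fix $\tau$ so small that $(1-\tau)^{-k}\leqslant\delta^{-1/(10d)}$ for all small
$\delta$. Then
$$\|\Pi\chi\Delta_\delta\|\leqslant(1-\tau)^{-k}\|P^k\chi\Delta_\delta\|
\leqslant\delta^{1/(10d)}.$$
Since $Q_\delta\to1$ strongly, we have
$\Pi\chi=\Pi\chi Q_1+\sum_{j\geqslant0}\Pi\chi\Delta_{2^{-j}}$. The series
converges in norm, and each term is Hilbert--Schmidt.

{\bf Step 3.} \emph{Conclusion.}

If the theorem fails, there are $\xi_n\in L^2(G)$ with $\int_B\xi_n=0$,
$\|\xi_n\|_{L^2(B)}=1$ and $\|\lambda_\gamma\xi_n-\xi_n\|_{L^2(B)}\to0$ for all
$\gamma\in\Gamma$. Every compact set is covered by finitely many
$\Gamma$-translates of $B$. So $(\xi_n)$ is bounded in $L^2_{\rm loc}(G)$, and
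$\lambda_\gamma\xi_n-\xi_n\to0$ in $L^2_{\rm loc}(G)$. Any local weak limit point
is $\Gamma$-invariant, hence constant, and has mean zero on $B$. Thus
$\one_{\supp\chi}\xi_n\to0$ weakly, and Step 2 gives
$\|\Pi\chi\xi_n\|_2\to0$. By \eqref{energy},
$$\tau\|(1-\Pi)\chi\xi_n\|_2^2\leqslant
\langle(1-P)\chi\xi_n,\chi\xi_n\rangle\to0 .$$
So $\|\chi\xi_n\|_2\to0$, although $\|\chi\xi_n\|_2\geqslant1$. This
contradiction proves the theorem.\qed

\subsection{Proof of Corollary \ref{C}}
A \emph{test sequence} is a weakly null sequence in the unit ball of $L^2(G)$
with supports in a common compact set. For a finitely supported measure $\nu$,
let $e(\nu)$ be the supremum of $\limsup\|\nu*f_n\|_2$ over test sequences. This
quantity is subadditive and submultiplicative. It is unchanged when $\nu$ is
replaced by its image $\check\nu$ under inversion, because
$\|\check\nu*f_n\|_2^2=\langle\nu*\check\nu*f_n,f_n\rangle$. It suffices to find
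$T\subset\Gamma\cap U$ whose uniform measure has $e<\frac12$. Indeed, if the
corollary failed for such a $T$, some orthonormal sequence in $L^2(B)$ would
violate this bound.

Let $O$ be a small open ball around $1$, and take $\chi=\one_O$ in Section
\ref{flat}. Let $\Pi_0$ be the projection of $L^2(O)$ onto the constants. By
Lemma \ref{extend} and Theorem \ref{A}, some $S$ gives $\|P-\Pi_0\|<1$ on
$L^2(O)$. Fix $k$ with $\|P^k-\Pi_0\|\leqslant\frac1{10}$. On $O$ we can write
$P^kf(x)=\sum_\gamma p(x,\gamma)f(\gamma x)$, where $p(x,\cdot)$ is a probability
vector supported on elements with $\gamma x\in O$. Its average $\mu_0$ over
$x\in O$ is a finitely supported probability measure on $\Gamma\cap OO^{-1}$.

Let $(f_n)$ be a test sequence, and put $f_{n,g}=\one_OR_gf_n$. Integrate the
inequality
$|\langle(P^k-\Pi_0)f_{n,g},f_{n,g}\rangle|\leqslant\frac1{10}\|f_{n,g}\|_2^2$
over $g\in G$. The term with $\Pi_0$ tends to $0$ by dominated convergence, and
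we obtain
$$\sum_\gamma\mu_0(\gamma)\operatorname{Re}\langle\lambda_\gamma f_n,f_n\rangle
\leqslant\tfrac1{10}\|f_n\|_2^2+o(1).$$
This stays true if we remove the atom at $1$ and renormalize. Approximating by
rational weights, we find $g_1,\dots,g_\ell\in\Gamma\cap OO^{-1}\setminus\{1\}$,
with repetitions allowed, such that every test sequence satisfies
$\frac1\ell\sum_i\operatorname{Re}\langle\lambda_{g_i}f_n,f_n\rangle
\leqslant\frac18+o(1)$.

Choose $y_i\in\Gamma\cap O$ so that the $2\ell$ elements $y_i,y_ig_i$ are
distinct. Let $\nu$ be uniform on the set $T_0$ that they form. By convexity,
$$\|\nu*f_n\|_2^2\leqslant\frac1\ell\sum_i
\Big\|\frac{f_n+\lambda_{g_i}f_n}2\Big\|_2^2\leqslant\frac9{16}+o(1),$$
so $e(\nu)\leqslant\frac34$. Finally choose $x$ and then $x'$ in $\Gamma\cap O$
so that $T=T_0xT_0x'T_0$ has $|T_0|^3$ elements. This is possible when $O$ is
small: each choice only has to avoid finitely many cosets of centralizers of
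non-central elements, and these are closed and nowhere dense. For small $O$ we
also have $T\subset U$. The uniform measure on $T$ is
$\nu*\delta_x*\nu*\delta_{x'}*\nu$, which has
$e\leqslant\frac{27}{64}<\frac12$.\qed

\begin{thebibliography}{GGMT25}
\bibitem[AE12]{AE12} M. Ab\'ert, G. Elek: {\it Dynamical properties of profinite
actions}, Ergodic Theory Dynam. Systems {\bf 32} (2012), 1805--1835.
\bibitem[BdS16]{BdS16} Y. Benoist, N. de Saxc\'e: {\it A spectral gap theorem in
simple Lie groups}, Invent. Math. {\bf 205} (2016), 337--361.
\bibitem[Bo03]{Bo03} J. Bourgain: {\it On the Erd\H{o}s--Volkmann and Katz--Tao
ring conjectures}, Geom. Funct. Anal. {\bf 13} (2003), 334--365.
\bibitem[BG08]{BG08} J. Bourgain, A. Gamburd: {\it On the spectral gap for
finitely-generated subgroups of $SU(2)$}, Invent. Math. {\bf 171} (2008), 83--121.
\bibitem[BG12]{BG12} J. Bourgain, A. Gamburd: {\it A spectral gap theorem in
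$SU(d)$}, J. Eur. Math. Soc. {\bf 14} (2012), 1455--1511.
\bibitem[BY13]{BY13} J. Bourgain, A. Yehudayoff: {\it Expansion in
$SL_2(\mathbb R)$ and monotone expanders}, Geom. Funct. Anal. {\bf 23} (2013),
1--41.
\bibitem[BISG17]{BISG17} R. Boutonnet, A. Ioana, A. Salehi Golsefidy: {\it Local
spectral gap in simple Lie groups and applications}, Invent. Math. {\bf 208}
(2017), 715--802; arXiv:1503.06473.
\bibitem[BrG03]{BrG03} E. Breuillard, T. Gelander: {\it On dense free subgroups
of Lie groups}, J. Algebra {\bf 261} (2003), 448--467. See also
arXiv:2605.20568.
\bibitem[CG85]{CG85} Y. Carri\`ere, \'E. Ghys: {\it Relations d'\'equivalence
moyennables sur les groupes de Lie}, C. R. Acad. Sci. Paris {\bf 300} (1985),
677--680.
\bibitem[DM76]{DM76} M. Duflo, C. C. Moore: {\it On the regular representation of
a nonunimodular locally compact group}, J. Funct. Anal. {\bf 21} (1976), 209--243.
\bibitem[GJS99]{GJS99} A. Gamburd, D. Jakobson, P. Sarnak: {\it Spectra of
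elements in the group ring of $SU(2)$}, J. Eur. Math. Soc. {\bf 1} (1999), 51--85.
\bibitem[GGMT25]{GGMT25} W. T. Gowers, B. Green, F. Manners, T. Tao: {\it On a
conjecture of Marton}, Ann. of Math. {\bf 201} (2025), 515--549.
\bibitem[HdS18]{HdS18} W. He, N. de Saxc\'e: {\it Sum-product for real Lie
groups}, arXiv:1806.06375.
\bibitem[Ho14]{Ho14} M. Hochman: {\it On self-similar sets with overlaps and
inverse theorems for entropy}, Ann. of Math. {\bf 180} (2014), 773--822.
\bibitem[Ke59]{Ke59} H. Kesten: {\it Symmetric random walks on groups}, Trans.
Amer. Math. Soc. {\bf 92} (1959), 336--354.
\bibitem[MY26]{MY26} S. Machado, Y. Yifrach: {\it Local spectral gap and the
Stuck--Zimmer conjecture}, arXiv:2609.39424.
\bibitem[Na58]{Na58} J. Nash: {\it Continuity of solutions of parabolic and
elliptic equations}, Amer. J. Math. {\bf 80} (1958), 931--954.
\bibitem[SX91]{SX91} P. Sarnak, X. Xue: {\it Bounds for multiplicities of
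automorphic representations}, Duke Math. J. {\bf 64} (1991), 207--227.
\bibitem[dS15]{dS15} N. de Saxc\'e: {\it A product theorem in simple Lie groups},
Geom. Funct. Anal. {\bf 25} (2015), 915--941.
\bibitem[Ta08]{Ta08} T. Tao: {\it Product set estimates for non-commutative
groups}, Combinatorica {\bf 28} (2008), 547--594.
\bibitem[Ta10]{Ta10} T. Tao: {\it Sumset and inverse sumset theory for Shannon
entropy}, Combin. Probab. Comput. {\bf 19} (2010), 603--639.
\end{thebibliography}

\end{document}
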